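\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{sublem}[thm]{Sub-Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\bT}{\mathbb T}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bE}{\mathbb E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cY}{\mathcal Y}
\newcommand{\ve}{\varepsilon}
\newcommand{\tO}{\widetilde O}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cc}{\mathrm{c.c.}}

\begin{document}

\title{Analytic Anosov splittings on the three-torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An Anosov diffeomorphism with smooth invariant foliations is known to be smoothly conjugate to an algebraic one if it acts on a surface, or if it is symplectic. We construct volume preserving real-analytic Anosov diffeomorphisms of the three-torus whose stable and unstable foliations are real-analytic, and which are not $C^1$ conjugate to any affine map. So the conjecture of Flaminio and Katok fails in the lowest possible dimension, even for conservative maps. Moreover, one homotopy class can contain arbitrarily many pairwise non conjugate examples. The stable foliation is found as a fixed point of renormalization: we show that a standard map whose action drifts slowly through two resonances reproduces itself.
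\end{abstract}

\maketitle

\section{Introduction}

The invariant foliations of an Anosov system have smooth leaves but are, as a rule, only H\"older continuous. A long series of results shows that the exceptions tend to be algebraic. For {\em diffeomorphisms} see \cite{Avez,HK,FK,Ghys93} on the two-torus and, in any dimension, Benoist--Labourie \cite{BL}, who treat transitive maps preserving a smooth symplectic form or a smooth connection (see also \cite{Feres}). For {\em flows} see Ghys \cite{Ghys87} in dimension three, Benoist--Foulon--Labourie \cite{BFL} in the contact case, and Fang \cite{Fang} in dimension five in the presence of an invariant pseudo-Riemannian metric.

Above the lowest dimension these theorems rely on an invariant geometric structure. Flaminio and Katok \cite{FK} conjectured that none is needed. For smooth data their conjecture reads:\footnote{They only ask for $C^2$ foliations. The examples of de la Llave \cite{dlL} on $\bT^d$, $d\geq4$, show that finitely smooth foliations do not force a $C^\infty$ conjugacy. Those maps are $C^k$ conjugate to linear ones and leave (FK) untouched.}
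\begin{quote}
(FK) {\em A $C^\infty$ Anosov diffeomorphism with $C^\infty$ stable and unstable foliations is $C^\infty$ conjugate to an automorphism of an infranilmanifold.}
\end{quote}
In this paper we settle (FK) in dimension three, and we do so within the class of volume preserving maps.

Let us see what is at stake. Replacing the map $F$ by its inverse, we may suppose that $E^u$ is a plane field and $E^s$ a line field on $\bT^3$. The plane field is understood. Its holonomies are one dimensional, the theory of circle diffeomorphisms applies, and Gu \cite{Gu} has shown that if it is $C^{2+}$ then the stable exponent of every periodic orbit is that of the linear model. The holonomies of the line field are maps of a surface, for which there is no such theory. If $F$ preserves a volume one may hope that area preservation makes up for this.

\vskip.2cm
{\bf First question}: Is a volume preserving Anosov diffeomorphism of $\bT^3$ with smooth splitting smoothly conjugate to a linear map?
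\vskip.2cm

\noindent If it is not, the linear model might still be accompanied by just a few sporadic companions.

\vskip.2cm
{\bf Second question}: Is there a bound on the number of smooth conjugacy classes of such maps in one homotopy class?
\vskip.2cm

\noindent We answer both questions in the negative, with real-analytic examples.

The stable foliation is built before the map. Since $F$ sends long pieces of stable leaves to short ones, it renormalizes the flow along $E^s$. Conversely, a flow which is a fixed point of renormalization comes with a map that preserves its orbits. So we look for an analytic flow on $\bT^3$ that is self-similar without being linearizable. Its return map will be close to
\begin{equation}\label{eq:model}
\theta'=\theta+2\pi\delta+\ve P\sin y,\qquad y'=y+2\pi(\omega-b\sin\theta'),
\end{equation}
with $\delta$ and $\ve$ small. The variable $\theta$ drifts slowly, and the frequency $\omega-b\sin\theta$ of $y$ sweeps an interval. We arrange that the interval contains $1/12$ and $1/13$. The resonance $1/k$ has strength $\ve^k$. If $\theta$ is used as the new time, crossing it produces a sinusoidal shear of size $\ve^k\delta^{-3/2}$. For $\ve=\delta^{1/8}$ the two resonances therefore produce two transverse shears, of sizes $1$ and $\ve$. This is again a map of the form \eqref{eq:model}. Each resonance is crossed twice, and the interference between the two crossings lets us adjust the new $b$ and $P$ so that they equal the old ones.

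\begin{rem}
Several ingredients are borrowed. Non trivial fixed points of renormalization describe the breakup of invariant tori \cite{MacKay}, and one was constructed with computer assistance by Koch \cite{Koch04}. The elimination of non resonant modes in Appendix \ref{app:elim} is a variant of Koch's \cite{Koch99}. The jump at a slowly crossed resonance is the scattering on resonances studied by Neishtadt and his collaborators, see e.g. \cite{VNM}. That a small frequency can make a renormalization step asymptotically explicit, and return the same model, is familiar from the work of Helffer and Sj\"ostrand on Harper's equation \cite{HS}. The positivity used in Appendix \ref{app:frozen} is that of the semi-standard map \cite{GP}. We prove all that we need from these sources, and no computer is involved.
\end{rem}

Section \ref{sec:def} introduces the objects and states the results. In Section \ref{sec:fixed} we describe one step of renormalization (Lemma \ref{lem:key}) and deduce the main theorem from it. That lemma is proved in Section \ref{sec:cross}. Section \ref{sec:ex} treats higher dimensions and flows. The two appendices contain the normal form and the computation of its relevant coefficients.

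\vskip.2cm
{\bf Notation.} We put $\bT=\bR/2\pi\bZ$, and analytic means real-analytic. The letters $C,c$ denote positive constants that may change from line to line. The symbols $O$ and $o$ refer to the limit $N\to\infty$, where $N$ is the integer in \eqref{eq:A}, and are uniform in the remaining parameters. We write $\tO(x)$ for $O(x\ln^CN)$.

\section{Definitions and main results}\label{sec:def}

To tell our maps from the algebraic ones we use the weakest rate of expansion. For an Anosov diffeomorphism $F$ let
\[
\varrho_+(F)=\limsup_{n\to\infty}\max_x\|D_xF^{-n}|_{E^u}\|^{\frac1n},\qquad
\varrho_-(F)=\limsup_{n\to\infty}\min_x\|D_xF^{-n}|_{E^u}\|^{\frac1n}.
\]
Both numbers are invariant under $C^1$ conjugacy. They coincide for an affine map of an infranilmanifold, since for a suitable metric the norms do not depend on $x$.

We use coordinates $(t,y,\theta)$ on $\bT^3$. For a large integer $N$ let
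\begin{equation}\label{eq:A}
A(t,y,\theta)=(\theta,\ 13y-t-N\theta,\ 12y-t+N\theta).
\end{equation}
The characteristic polynomial is $\lambda^3-(N+13)\lambda^2+(25N+1)\lambda-1$. Hence $A\in SL(3,\bZ)$ is hyperbolic, with eigenvalues
\[
\delta=\frac{1+o(1)}{25N},\qquad 25+o(1),\qquad N+O(1).
\]
The stable eigenvector is $(1,\omega,\delta)$, where
\begin{equation}\label{eq:eigen}
13\omega-1-N\delta=\delta\omega,\qquad 12\omega-1+N\delta=\delta^2 .
\end{equation}
In particular $\omega=\frac2{25}+O(\delta)$. Throughout the paper
\[
\ve=\delta^{1/8},\qquad L=(\ln\delta)^2,\qquad \nu(\theta)=\tfrac2{25}-b\sin\theta,\qquad b\in\left(\tfrac1{300},\tfrac1{250}\right).
\]
Since $\frac1{12}-\frac2{25}=\frac1{300}$ and $\frac2{25}-\frac1{13}=\frac1{325}$, the function $\nu$ takes the value $\frac1{13}$ twice in $(0,\pi)$ and the value $\frac1{12}$ twice in $(\pi,2\pi)$. At the two points where $\nu=\frac1k$ we have $\nu'=\pm d_k(b)$, with
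\[
d_k(b)=\sqrt{b^2-\left(\tfrac2{25}-\tfrac1k\right)^2}>0,\qquad k\in\{12,13\}.
\]

By a {\em Hamiltonian} we mean the sum of a function on $\bT^3$ and a linear function of $(y,\theta)$. It defines on $\bT^3$ a vector field and a closed two-form whose kernel is spanned by that field:
\[
X_H=\partial_t+H_\theta\partial_y-H_y\partial_\theta,\qquad \Omega_H=d\theta\wedge dy-dH\wedge dt .
\]
Thus $X_Hu=u_t+\{u,H\}$, where $\{u,H\}=u_yH_\theta-u_\theta H_y$. If a vector field has $t$-component $1$, its {\em transition map} $T_s$ follows the orbits from $t=0$ to $t=s$, and its {\em period map} is $T_{2\pi}$. These are always regarded as maps of the universal cover $\bR^2$.

Renormalization amplifies some Fourier modes by a power of $1/\delta$. So it is not enough to know that a map is close to \eqref{eq:model}: we must also know that its $k$-th harmonic in $y$ has size about $\ve^{|k|}$. We record this by replacing $\ve$ with a complex variable $z$.

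\begin{defin}
A holomorphic function of $(z,y,\theta)$, periodic in $(y,\theta)$, is {\em graded} if, for each $m$, the coefficient of $z^m$ in its Taylor series at $z=0$ is a trigonometric polynomial of degree at most $m$ in $y$. Let $\cS$ be the set of graded functions $\Sigma$ on $\{|z|<1,\ |\Im y|<1,\ |\Im\theta|<1\}$ which are real for real arguments and satisfy $|\Sigma|\leq\ve^3$.
\end{defin}

By Montel's theorem the convex set $\cS$ is compact for locally uniform convergence. Graded functions are stable under sums, products, derivatives in $(y,\theta)$, limits, and substitutions $(y,\theta)\mapsto(y+u,\theta+v)$ with $u,v$ graded. Hence implicit functions and flows obtained from graded data by successive approximation are graded.

Let $\varphi_b^t$ be the flow on $\bR^2$ of $H_b=\omega\theta+b\cos\theta-\delta y$. Let $g_S:(y,\theta)\mapsto(y',\theta')$ be the area preserving map with generating function $S$, that is
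\[
y'=y+S_\theta(y,\theta'),\qquad \theta'=\theta-S_y(y,\theta').
\]
The precise form of \eqref{eq:model} is
\begin{equation}\label{eq:family}
f_{b,P,\Sigma}=\varphi_b^{2\pi}\circ g_S\big|_{z=\ve},\qquad S=zP\cos y+\Sigma,\qquad \Sigma\in\cS .
\end{equation}
This formula makes sense for all bounded $b,P\geq0$. The holonomy of the stable foliation in our main theorem is analytically conjugate to one of these maps.

\begin{thm}\label{thm:main}
For all $b_*\in(\frac1{300},\frac1{250})$ outside a finite set, and all $N$ large enough depending on $b_*$, there is an analytic Anosov diffeomorphism $F$ of $\bT^3$, homotopic to $A$, such that:
\begin{enumerate}[(i)]
\item $F$ preserves an analytic volume form;
\item $E^s$ is an analytic line field, and $E^u$ is the constant unstable plane field of $A$;
\item $\varrho_+(F)=\frac1{25}+12b_*+o(1)$ and $\varrho_-(F)=o(1)$.
\end{enumerate}
\end{thm}

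By (iii) we have $\varrho_-(F)\neq\varrho_+(F)$ for large $N$, and finitely many given values of $b_*$ yield different values of $\varrho_+$. This answers our two questions.

\begin{cor}\label{cor:three}
There are volume preserving analytic Anosov diffeomorphisms of $\bT^3$, with analytic splitting, which are not $C^1$ conjugate to any affine map. The number of their $C^1$ conjugacy classes in the homotopy class of $A$ tends to infinity with $N$.
\end{cor}

The next consequence is proved in Section \ref{sec:ex}.

\begin{cor}\label{cor:more}
Non algebraic diffeomorphisms as in Corollary \ref{cor:three} exist on $\bT^d$ for every $d\geq5$. There are also volume preserving analytic Anosov flows in dimension four, with analytic strong stable and unstable bundles, which are not $C^1$ orbit equivalent to any algebraic flow.
\end{cor}

\begin{rem}
Corollary \ref{cor:three} shows that the symplectic form in the theorem of \cite{BL} cannot be replaced by a volume form. By that same theorem our maps preserve no smooth connection. The construction says nothing about diffeomorphisms of $\bT^4$, and we do not estimate how large $N$ must be.
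\end{rem}

\section{A self-similar flow}\label{sec:fixed}

The following lemma describes one step of renormalization. We suspend $f_{b,P,\Sigma}$ to a flow, change coordinates by a map close to $A$, and find a period map of the same family.

\begin{lem}\label{lem:key}
For all $b_*\in(\frac1{300},\frac1{250})$ outside a finite set there are constants $\kappa_k>0$ and $\sigma_k,\Delta_k^*\in\bR$, $k\in\{12,13\}$, with the following property. Let $(\beta,P)$ vary in a compact subset of $\bR\times(0,\infty)$, let $N$ be large, $b=b_*+\ve^2\beta$ and $\Sigma\in\cS$. Then there are $\hat b,\hat P\geq0$, $\hat\Sigma\in\cS$ and $\Delta_k\in\bR$ such that:
\begin{enumerate}[(a)]
\item There are an analytic Hamiltonian field $X=(1,\nu(\theta)+o(1),\delta+o(\delta))$, with two-form $\Omega$, and an analytic area preserving diffeomorphism $\Theta$ of $\bT^2$, with $\|\Theta-\id\|_{C^1}=o(1)$, such that the period map of $X$ is $\Theta^{-1}\circ f_{b,P,\Sigma}\circ\Theta$.
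\item There is an analytic diffeomorphism $\cY$ of $\bT^3$ which changes only $y$, with $\|\cY-\id\|_{C^1}=o(1)$. The composition $B$ of $A\circ\cY$ with a translation in $(y,\theta)$ sends the orbits of $X$ to those of an analytic field $\hat X$ with $t$-component $1$ and period map $f_{\hat b,\hat P,\hat\Sigma}$. On each torus $\{\theta=s\}$ we have $B^*(d\theta\wedge dy)=\delta^{-1}\Omega$.
\item For $s\in[0,2\pi]$ the transition maps $T_s,\hat T_s$ of $X,\hat X$ preserve area, and their derivatives have the form $\left(\begin{smallmatrix}1&O(1)\\0&1\end{smallmatrix}\right)+o(1)$.
\item With $c_k=|\cos(\delta^{-1}\Delta_k+\sigma_k)|$,
\begin{gather}
2\pi\hat b=\kappa_{12}P^{12}c_{12}+o(1),\qquad \hat P=\kappa_{13}P^{13}c_{13}+o(1),\label{eq:out}\\
\Delta_k=\Delta_k^*+\ve^2kd_k(b_*)\left(\frac\beta{b_*}-\frac{P^2}{16\sin^2(\pi/k)}\right)+o(\ve^2).\label{eq:Delta}
\end{gather}
\item For fixed $N$, the numbers $\hat b,\hat P,\Delta_k$ depend continuously on $(\beta,P,\Sigma)$. So does $\hat\Sigma$, on the set where $\hat b\hat P\neq0$.
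\end{enumerate}
\end{lem}

We postpone the proof to Section \ref{sec:cross} and first draw the consequences.

\subsection{The fixed point}

\begin{lem}\label{lem:fixed}
For $N$ large there are $(\beta,P)$, in a compact set independent of $N$, and $\Sigma\in\cS$, such that $(\hat b,\hat P,\hat\Sigma)=(b,P,\Sigma)$.
\end{lem}

\begin{proof}
Choose $P_*$ so large that $\kappa_{12}P^{12}>2\pi b_*$ and $\kappa_{13}P^{13}>P$ at $P=P_*$. Since $\sin^2\frac\pi{12}\neq\sin^2\frac\pi{13}$, the functions
\[
x_k=\frac\beta{b_*}-\frac{P^2-P_*^2}{16\sin^2(\pi/k)},\qquad k\in\{12,13\},
\]
are coordinates near $(\beta,P)=(0,P_*)$. Fix $\eta>0$ so small that the two inequalities hold on the box $|x_k|\leq\eta$. We add two unknowns $\tau_k\in[0,\frac\pi2]$, the intended values of the interference phases. By \eqref{eq:Delta} there are integers $M_k$, depending only on $N$, such that
\[
E_k:=\delta^{-1}\Delta_k+\sigma_k-\pi M_k-\tau_k=\delta^{-1}\ve^2\big(kd_k(b_*)x_k+o(1)\big).
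\]
By \eqref{eq:out},
\[
\begin{split}
E'_{12}&:=2\pi(b-\hat b)+\kappa_{12}P^{12}(c_{12}-\cos\tau_{12})=2\pi b_*-\kappa_{12}P^{12}\cos\tau_{12}+o(1),\\
E'_{13}&:=P-\hat P+\kappa_{13}P^{13}(c_{13}-\cos\tau_{13})=P-\kappa_{13}P^{13}\cos\tau_{13}+o(1).
\end{split}
\]
So, for large $N$, the function $E_k$ is negative at $x_k=-\eta$ and positive at $x_k=\eta$, while $E'_k$ is negative at $\tau_k=0$ and positive at $\tau_k=\frac\pi2$.

Define a map of $[-\eta,\eta]^2\times[0,\frac\pi2]^2\times\cS$ into itself as follows. Send $x_k$ to the point of $[-\eta,\eta]$ nearest to $x_k-E_k$, and $\tau_k$ to the point of $[0,\frac\pi2]$ nearest to $\tau_k-E_k'$. Send $\Sigma$ to $\min\{1,\hat b/b\}\min\{1,\hat P/P\}\,\hat\Sigma$. The map is continuous by (e), so it has a fixed point by the Schauder--Tychonoff theorem. The sign conditions prevent $x_k$ and $\tau_k$ from being endpoints, hence $E_k=E_k'=0$. The equations $E_k=0$ give $c_k=\cos\tau_k$. Then $E_k'=0$ gives $\hat b=b$ and $\hat P=P$, and finally $\hat\Sigma=\Sigma$.
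\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[{\bf Proof of Theorem \ref{thm:main}}]
We use the objects of Lemma \ref{lem:key} at the fixed point.

{\em Step 1: a map preserving the orbits of $X$.} We have $T_{2\pi}\Theta^{-1}=\Theta^{-1}\hat T_{2\pi}$ on $\bR^2$. Therefore
\[
\Psi(s,\hat T_sw)=(s,T_s\Theta^{-1}w),\qquad s\in\bR,\ w\in\bR^2,
\]
defines an analytic diffeomorphism of $\bR^3$ commuting with the translations of $2\pi\bZ^3$. It descends to $\bT^3$ and sends $\hat X$ to $X$. Put $F_0=\Psi\circ B$. This analytic diffeomorphism is homotopic to $A$, permutes the orbits of $X$, and satisfies $t\circ F_0=\theta$. The forms $F_0^*\Omega$ and $\delta^{-1}\Omega$ have the same kernel. By (b) and (c) they agree on the transverse tori $\{\theta=s\}$. Hence
\begin{equation}\label{eq:area}
F_0^*\Omega=\delta^{-1}\Omega .
\end{equation}

{\em Step 2: transverse expansion.} Identify $T\bT^3/\bR X$ with the plane $\{dt=0\}$. Let $M(x)$ be the inverse of the map induced by $D_xF_0$. The matrix $A^{-1}$ sends $(0,v_1,v_2)$ to $(12v_1-13v_2,\,v_1-v_2,\,0)$. Modulo $X$, and up to $o(|v|)$, this is the vector $\big(0,(1-12\nu)v_1+(13\nu-1)v_2,0\big)$. Using (a), (b) and (c), we find at $x=(t,y,\theta)$
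\[
M(x)=\begin{pmatrix}m(\theta)&O(1)\\0&0\end{pmatrix}+o(1),\qquad m(\theta)=\tfrac1{25}+12b_*\sin\theta .
\]
The maximum of $|m|$ is $m_*=m(\frac\pi2)=\frac1{25}+12b_*<\frac1{10}$. The function $m$ has a zero, because $b_*>\frac1{300}$.

Let $\eta>0$ be small. After multiplying $v_2$ by a large constant we have $\|M(x)-\operatorname{diag}(m(\theta),0)\|\leq\eta$ in the maximum norm, for all large $N$. Thus $\|M(x)\|\leq|m(\theta)|+\eta$. Where $m(\theta)>2\eta$, the matrix $M(x)$ preserves the cone $|v_2|\leq|v_1|$ and multiplies the norm of its vectors by at least $m(\theta)-\eta$.

Next, let $I$ be a fixed interval. A segment of $X$-orbit along which $t$ runs over $I$ is the image under $F_0$ of a segment along which $\theta$ runs over $I$. Along the latter $t$ increases by at least $|I|/2\delta>4\pi$, so it contains a segment of the first kind. By induction $F_0$ has arbitrarily long orbit segments in $\{\theta\in I\}$. Take for $I$ first an interval where $m\geq m_*-\eta$, then one where $|m|\leq\eta$. The products $M_n(x)=M(x)\cdots M(F_0^{n-1}x)$ then satisfy
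\begin{equation}\label{eq:rates}
(m_*-2\eta)^n\leq\max_x\|M_n(x)\|\leq(m_*+\eta)^n,\qquad \min_x\|M_n(x)\|\leq(2\eta)^n .
\end{equation}

{\em Step 3: straightening the unstable foliation.} Let $\ell=t+\ell_2y+\ell_3\theta$ be the linear form with $\ell\circ A=\delta\ell$. Its kernel is the unstable plane of $A$. The equations $\ell_2+\ell_3=-\delta$ and $(13-\delta)\ell_2+12\ell_3=0$ give $\ell_2,\ell_3=O(\delta)$, so $\ell(X)>0$. Let $\phi_s$ be the flow of $X/\ell(X)$. Lift $F_0$ to $\bR^3$. The function $\psi=\ell\circ F_0-\delta\ell$ is periodic, and we define
\[
F(x)=\phi_{-\psi(x)}(F_0(x)).
\]
This map descends to $\bT^3$, is homotopic to $A$, and satisfies $\ell\circ F=\delta\ell$.

The map $(w,s)\mapsto\phi_s(w)$ is an analytic diffeomorphism from $\ker\ell\times\bR$ onto $\bR^3$. In these coordinates $F(w,s)=(\bar F(w),\delta s)$, where $\bar F$ is the diffeomorphism induced by $F_0$ on the space of orbits. So $F$ is an analytic diffeomorphism. It preserves the splitting $\bR X\oplus\ker\ell$ and contracts the first factor by $\delta$.

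Since $|\ell\circ F_0^n-\delta^n\ell|\leq2\|\psi\|_\infty$, the points $F^n(x)$ and $F_0^n(x)$ lie on the same orbit at a distance bounded uniformly in $x$ and $n$. Hence the inverse of $D_xF^n|_{\ker\ell}$ has norm comparable to $\|M_n(x)\|$, with constants independent of $x$ and $n$. By \eqref{eq:rates}, $F$ is Anosov and satisfies (ii) and (iii). Finally, sliding along the orbits does not change the pull-back of $\Omega$. So $F^*\Omega=\delta^{-1}\Omega$ by \eqref{eq:area}, and $F$ preserves the volume form $d\ell\wedge\Omega$.
\end{proof}

\section{Crossing the resonances}\label{sec:cross}

This section contains the proof of Lemma \ref{lem:key}.

\subsection{Suspension and normal form}

Fix a smooth $\chi:[0,2\pi]\to[0,1]$ equal to $0$ near $0$ and to $1$ near $2\pi$. The isotopy $g_{\chi(t)S}$ is generated by $\chi'(t)S(y,\theta')$, regarded as a function of the image point $(y',\theta')$. Here $y'-y=\chi\Sigma_\theta=O(\ve^3)$. Hence $\varphi_b^t\circ g_{\chi(t)S}$ is generated by a Hamiltonian
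\begin{equation}\label{eq:susp}
H=H_b+G,\qquad G=zP\chi'(t)\cos(y-t\nu(\theta))+O(\ve^3),\qquad t\in[0,2\pi].
\end{equation}
The function $G$ is graded, smooth in $t$, and zero near $t=0$ and $t=2\pi$. The error estimate holds, with two $t$-derivatives, for $|z|<1$ and $|\Im y|,|\Im\theta|\leq\frac12$. It therefore holds in the norm $\|\cdot\|_{1/4}$, where
\[
\|G\|_r=\sum_{j,k,l}|G_{jkl}|e^{r(|k|+|l|)},\qquad G=\sum_{j,k,l}G_{jkl}\,e^{i(ky-jt+l\theta)} .
\]
At $z=\ve$ the period map of $H$ is $f_{b,P,\Sigma}$.

Call $(j,k)$ {\em resonant} if $|j-\frac2{25}k|\leq\frac1{150}|k|$. For $(j,k)\neq0$ this means $\frac{150}{13}\leq k/j\leq\frac{150}{11}$. So the resonant pairs are $(0,0)$, $\pm(1,12)$, $\pm(1,13)$, and certain pairs with
\begin{equation}\label{eq:others}
|j|\geq2,\qquad |k|\leq14|j|,\qquad |k|-|k-12j|\geq11|j| .
\end{equation}
Call the mode $(j,k,l)$ {\em removable} if $(j,k)$ is not resonant and $|l|\leq L(|j|+|k|)$. Let $\bE$ be the projection onto the removable modes. The next lemma is proved in the appendices.

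\begin{lem}\label{lem:nf}
There are polynomials $Q_{12},Q_{13}$, independent of all parameters, with $\deg Q_k=k-1$ and $Q_k(-x)=(-1)^{k-1}Q_k(x)$, for which the following holds. There is $\Theta$ as in Lemma \ref{lem:key}(a) such that $\Theta^{-1}\circ f_{b,P,\Sigma}\circ\Theta$ is the period map of a real Hamiltonian
\[
\widetilde H=h(\theta)-\delta y+V(t,y,\theta).
\]
Here $h-\omega\theta$ is periodic, $\bE V=0$, and $V$ has no modes with $(j,k)=0$. Moreover
\begin{gather}
|V_{jkl}|\leq(L^2\ve)^{|k|}e^{-|l|/8},\label{eq:coeff}\\
h=\tfrac2{25}\theta+b\cos\theta+\ve^2\frac{P^2\nu'}{16\sin^2\pi\nu}+\tO(\ve^3),\label{eq:h}
\end{gather}
and for $k\in\{12,13\}$ the functions $a_k(\theta)=\ve^{-k}\sum_lV_{1kl}e^{il\theta}$ satisfy
\begin{equation}\label{eq:a}
a_k(\theta)=P^kQ_k(\nu'(\theta))+\tO(\ve)\qquad\text{whenever }\nu(\theta)=1/k .
\end{equation}
The estimate \eqref{eq:h} holds on $[0,2\pi]$ with any fixed number of derivatives. For fixed $N$ all these objects depend continuously on $(b,P,\Sigma)$.
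\end{lem}

The values of $b_*$ excluded in Lemma \ref{lem:key} are the finitely many for which one of the numbers $Q_k(d_k(b_*))$ vanishes. We take $X=X_{\widetilde H}$. Every mode of $V$ has $|j|\leq|k|+|l|$, so $X$ is analytic in all three variables. By \eqref{eq:coeff}, the $a_k$ and their derivatives are $\tO(1)$.

\subsection{The slow variable as time}

Put $u_k=ky-t$ for $k\in\{12,13\}$. For all integers $j,k$ we have
\[
ky-jt=(13j-k)u_{12}+(k-12j)u_{13}.
\]
The variable $u_{13}$ will become the new $y$. We reintroduce $z$ accordingly, multiplying $V_{jkl}$ by $(z/\ve)^{|k-12j|}$. The resulting function, still called $V$, is graded with respect to $u_{13}$ and is unchanged at $z=\ve$. For real $\theta$, $|z|\leq2$ and $(u_{12},u_{13})$ in any fixed complex strip,
\begin{equation}\label{eq:V}
V=\delta^{3/2}v+\tO(\ve^{22}),\qquad v=a_{12}(\theta)e^{iu_{12}}+za_{13}(\theta)e^{iu_{13}}+\cc
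\end{equation}
Here and below $\cc$ is the holomorphic extension of the complex conjugate from real arguments. To check \eqref{eq:V} note that $\ve^{12}=\delta^{3/2}$. By \eqref{eq:coeff}, the pairs \eqref{eq:others} contribute at most $C\sum_{j\geq2}(CL^{28}\ve^{11})^j$. A non resonant pair contributes at most $\ve^{-C(|j|+|k|)}e^{-L(|j|+|k|)/8}$, and the sum of these terms is smaller than any power of $\delta$.

In particular $V_y=o(\delta)$. Together with \eqref{eq:h} this gives Lemma \ref{lem:key}(a), and (c) for $X$.

Define $\cY(t,y,\theta)=(t,Y,\theta)$ with $Y=y-V/\delta$. Let $W$ be the function $V$ expressed in the coordinates $(t,Y,\theta)$. Then $y=Y+W/\delta$ and $\widetilde H=h-\delta Y$, so
\begin{equation}\label{eq:Omega}
\Omega=\delta\,dY\wedge dt+d\theta\wedge\big(dY-h'\,dt+\delta^{-1}dW\big).
\end{equation}
Parametrized by $s=\theta$, the orbits of $X$ therefore solve
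\[
\dot t=\delta^{-1}+\delta^{-2}W_Y,\qquad \dot Y=\delta^{-1}h'-\delta^{-2}W_t .
\]
From now on $u_k=kY-t$. Put
\[
\Phi_k(s)=k\big(h(s)-h(0)\big)-s,\qquad p=u_{12}-\Phi_{12}(s)/\delta,\qquad q=u_{13}-\Phi_{13}(s)/\delta .
\]
Since $\partial_Y=12\partial_p+13\partial_q$ and $\partial_t=-\partial_p-\partial_q$, the equations become
\begin{equation}\label{eq:ham}
\dot q=K_p,\qquad \dot p=-K_q,\qquad K=\delta^{-2}W .
\end{equation}
Expanding the identity $W=V(t,Y+W/\delta,\theta)$ and using \eqref{eq:V}, we get on any fixed strip
\begin{equation}\label{eq:K}
K=K_{12}+K_{13}+\tfrac12\partial_Y(v^2)+\tO(\ve^4),
\end{equation}
where $\ve^4=\delta^{1/2}$ and
\[
K_{12}=\delta^{-\frac12}a_{12}(s)e^{i\Phi_{12}/\delta}e^{ip}+\cc,\qquad K_{13}=z\delta^{-\frac12}a_{13}(s)e^{i\Phi_{13}/\delta}e^{iq}+\cc
\]

The coordinates of the image under $A\circ\cY$ are $(s,\,u_{13}-Ns,\,u_{12}+Ns)$. They equal $(0,q,p)$ at $s=0$. By \eqref{eq:eigen} they equal $(2\pi,\,q+2\pi\omega,\,p+2\pi\delta)$ at $s=2\pi$. So the new period map is the time $2\pi$ map of \eqref{eq:ham}, followed by the translation by $2\pi(\omega,\delta)$. Also $du_{12}\wedge du_{13}=dY\wedge dt$, so \eqref{eq:Omega} gives the last claim of (b).

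\subsection{Two shears}

We must integrate \eqref{eq:ham}, in which the Hamiltonian is large but oscillates rapidly. Consider the phases $\Phi=m\Phi_{12}+m'\Phi_{13}$ with integers $0<|m|+|m'|\leq2$. Their critical points occur where $h'\in\{\frac1{13},\frac2{25},\frac1{12}\}$, so they are uniformly non degenerate. For these phases, and any interval $I\subset[0,2\pi]$,
\begin{equation}\label{eq:osc}
g=\tO(1),\quad g'=\tO(\delta^{-1/2})\quad\Longrightarrow\quad \int_Ig\,e^{i\Phi/\delta}\,ds=\tO(\delta^{1/2}).
\end{equation}
This follows by discarding the $\delta^{1/2}$-neighborhood of the critical points and integrating by parts once.

Let $I_{13}=[0,\pi]$ and $I_{12}=[\pi,2\pi]$. In the interior of $I_k$ the phase $\Phi_k$ has two critical points $s_k^\pm$, which lie within $O(\ve^2)$ of the solutions of $\nu=1/k$. The derivative of the other phase is bounded away from zero on $I_k$. For $s\in I_k$ put
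\[
U_k(s)=\delta^{-1/2}\int_{\min I_k}^sa_k\,e^{i\Phi_k/\delta},
\]
and let $J_{13}=zU_{13}e^{iq}+\cc$ and $J_{12}=U_{12}e^{ip}+\cc$, so that $\partial_sJ_k=K_k$. We have $U_k=O(1)$. Indeed $a_k(s_k^\pm)=O(1)$ by \eqref{eq:a}, and near $s_k^\pm$ van der Corput's lemma bounds the contribution of this constant. The contribution of $a_k-a_k(s_k^\pm)$ is $\tO(\delta^{1/2})$, by an integration by parts.

\begin{sublem}\label{sub:shear}
For $|z|\leq2$ and initial data in any fixed complex strip, the solutions of \eqref{eq:ham} exist on $[0,2\pi]$ if $N$ is large. Along them, $q$ and $p+\partial_qJ_{13}$ vary by $\tO(\ve^4)$ on $I_{13}$, while $p$ and $q-\partial_pJ_{12}$ vary by $\tO(\ve^4)$ on $I_{12}$.
\end{sublem}

\begin{proof}
Since $U_k=O(1)$, the conclusion confines the solution to a strip whose width does not depend on $N$. By continuity, it is enough to prove the estimates as long as the solution stays in a slightly wider strip.

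Consider $I_{13}$ and let $\psi(s,q,p)$ be one of the two quantities. With $\{\psi,K\}=\psi_qK_p-\psi_pK_q$ we have $\partial_s\psi+\{\psi,K_{13}\}=0$. Hence, by \eqref{eq:K},
\[
\dot\psi=\psi_q\,\partial_pK_{12}+\{\psi,\tfrac12\partial_Y(v^2)\}+\tO(\ve^4).
\]
Write $K_{12}=\delta^{-1/2}(Z+Z^*)$, where $Z=a_{12}e^{i\Phi_{12}/\delta}e^{ip}$ and $Z^*$ is the conjugate term. Let $R=\delta^{1/2}(Z+Z^*)/\Phi_{12}'$. Then $R=\tO(\ve^4)$ and $\partial_sR=\partial_pK_{12}+\tO(\ve^4)$. Also $\psi_{qp}=0$, $\dot q=\partial_pK_{12}+\tO(1)$ and $\dot p=-\partial_qK_{13}+\tO(1)$. Therefore
\[
\begin{split}
\frac d{ds}(\psi-\psi_qR)={}&\{\psi,\tfrac12\partial_Y(v^2)\}-R\,\partial_s\psi_q+\psi_qR_p\,\partial_qK_{13}\\
&-\psi_{qq}R\,\partial_pK_{12}+\tO(\ve^4).
\end{split}
\]
Each of the four terms is a sum of expressions $ge^{i\Phi/\delta}$ as in \eqref{eq:osc}. The bounds on $g$ hold because $p$, $q$ and $U_{13}$ have derivative $\tO(\delta^{-1/2})$. It remains to check that the phase is never zero. In the first term the non oscillating part of $v^2$ is killed by $\partial_Y$. In the second and third the phases are $\pm\Phi_{12}\pm\Phi_{13}$. In the fourth,
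\[
R\,\partial_pK_{12}=i\big(Z^2-(Z^*)^2\big)/\Phi'_{12}.
\]
So \eqref{eq:osc} gives the claim on $I_{13}$. On $I_{12}$ one exchanges the roles of $p$ and $q$, and of the two indices.
\end{proof}

\subsection{Conclusion}

\begin{proof}[{\bf Proof of Lemma \ref{lem:key}}]
At $z=\ve$ we have $J_{13}=o(1)$. So Sub-Lemma \ref{sub:shear} and Cauchy's estimates give (c) for $\hat X$.

Let $U_k^*$ be the value of $U_k$ at the right end of $I_k$, and define
\[
\hat P=2|U_{13}^*|,\qquad 2\pi\hat b=2|U_{12}^*| .
\]
The translation in (b) is $(y,\theta)\mapsto(y+\arg U_{13}^*,\,\theta+\arg U_{12}^*)$. After it, the final values of $J_{13}$ and $J_{12}$ are $z\hat P\cos y$ and $2\pi\hat b\cos\theta$. By Sub-Lemma \ref{sub:shear}, the new period map is $\varphi_{\hat b}^{2\pi}\circ\hat g$, where
\[
\hat g(y,\theta)=(y',\theta')=(y,\ \theta+z\hat P\sin y)+\tO(\ve^4)
\]
for $|z|\leq2$, on any fixed strip. The map $\hat g$ is graded and real. It is also exact symplectic: $K$ is periodic in $(q,p)$, and $\varphi_{\hat b}^{2\pi}$ is an exact shear followed by the translation by $2\pi(\omega,\delta)$. Hence $(y'-y)d\theta'+(\theta-\theta')dy$ is the differential of a periodic function $\hat S(z,y,\theta')$, which we normalize to have mean zero. Thus $\hat g=g_{\hat S}$, with
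\[
\hat S=z\hat P\cos y+\hat\Sigma,\qquad \hat\Sigma=\tO(\ve^4).
\]
For large $N$ we get $\hat\Sigma\in\cS$, and (b) is proved. Every step is continuous in the data, except for the choice of $\arg U_k^*$ when $U_k^*=0$. This proves (e).

For (d), put $\Delta_k=\frac12|\Phi_k(s_k^+)-\Phi_k(s_k^-)|$ and $d_k=d_k(b_*)$. At the two critical points $\Phi_k''=\pm kd_k+o(1)$. By \eqref{eq:a}, the amplitudes there are $P^kQ_k(\pm d_k)+o(1)$, and these two values differ only by the sign $(-1)^{k-1}$. The stationary phase formula, whose error in $U_k^*$ is $\tO(\delta^{1/2})$, gives \eqref{eq:out} with
\[
\kappa_k=4|Q_k(d_k)|\sqrt{2\pi/(kd_k)}>0
\]
and a constant $\sigma_k\in\{\pm\frac\pi4\}$. Finally, by \eqref{eq:h},
\[
h=\tfrac2{25}\theta+b_*\cos\theta-\ve^2\nu'(\theta)\left(\frac\beta{b_*}-\frac{P^2}{16\sin^2\pi\nu(\theta)}\right)+\tO(\ve^3).
\]
To first order a non degenerate critical value changes by the value of the perturbation at the unperturbed critical point. At the local maximum of $\Phi_k$ we have $\nu'=-d_k+o(1)$, and at the local minimum $\nu'=d_k+o(1)$. This gives \eqref{eq:Delta}.
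\end{proof}

\section{Further examples}\label{sec:ex}

\begin{proof}[{\bf Proof of Corollary \ref{cor:more}}]
Let $F$ be given by Theorem \ref{thm:main}, with $\varrho_-(F)<\frac1{100}$ and $\varrho_+(F)>\frac1{25}$. For $d\geq5$ take a hyperbolic automorphism $A'$ of $\bT^{d-3}$ whose unstable eigenvalues have modulus at least $100$. The product $F\times A'$ is analytic, volume preserving and Anosov, and its splitting is analytic. It satisfies $\varrho_-\leq\frac1{100}<\varrho_+$, so it is not $C^1$ conjugate to an affine map.

The suspension of $F$ with constant roof is an analytic volume preserving Anosov flow with analytic strong bundles. For an algebraic flow, and a suitable metric, the norms of the derivative on the strong bundles do not depend on the point. A $C^1$ orbit equivalence conjugates the derivative cocycles on the normal bundles of the flows. Suppose that there is one from the suspension to an algebraic flow. Since $F^n$ contracts $E^s$ by exactly $\delta^n$, orbit segments of length $n$ are sent to segments whose length, divided by $n$, converges uniformly to a constant. Then $\|D_xF^{-n}|_{E^u}\|^{1/n}$ converges uniformly to a constant as well. This contradicts $\varrho_-(F)<\varrho_+(F)$.
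\end{proof}

\appendix

\section{Normal form: eliminating the removable modes}\label{app:elim}

\begin{lem}\label{lem:elim}
There are absolute constants $c,C>0$ with the following property. Let $H=\alpha\theta-\gamma y+b\cos\theta+G$, where $0\leq b\leq\frac1{250}$ and $\alpha,\gamma,G$ may be complex, and suppose
\[
|\alpha-\tfrac2{25}|+|\gamma|+\|G\|_{1/4}\leq c/L .
\]
Then there are $\widetilde G$ and an area preserving map $\Theta$ of the variables $(y,\theta)$ with
\[
\bE\widetilde G=0,\qquad \|\widetilde G\|_{1/8}\leq C\|G\|_{1/4},\qquad \|\Theta-\id\|_{1/8}\leq CL\|G\|_{1/4}.
\]
They depend continuously on the data and holomorphically on $(\alpha,\gamma,G)$. They are graded if $G$ is. For real data they are real, and replacing $G$ by $\widetilde G$ replaces the period map $f$ of $H$ by $\Theta^{-1}\circ f\circ\Theta$.
\end{lem}

\begin{proof}
Each $\|\cdot\|_r$ is a Banach algebra norm. Hence $\|w\circ(\id+v)\|_r\leq\|w\|_{r+\|v\|_r}$ for a substitution in $(y,\theta)$. Let $\nabla$ be the gradient in $(y,\theta)$, and let $\cD_*=\partial_t+\frac2{25}\partial_y$. If $u=\bE u$, the definition of removable modes gives
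\[
\|u_y\|_r\leq150\|\cD_*u\|_r,\qquad \|u_t\|_r\leq13\|\cD_*u\|_r,\qquad \|u_\theta\|_r\leq163L\|\cD_*u\|_r .
\]
Put $r_n=\frac18+2^{-n-4}$ and $G^{(0)}=G$. Suppose that $H^{(n)}=\alpha\theta-\gamma y+b\cos\theta+G^{(n)}$ has been constructed, with
\begin{equation}\label{eq:ind}
\|\nabla G^{(n)}\|_{r_n}\leq C_0c/L,\qquad e_n:=\|\bE G^{(n)}\|_{r_n}\leq4^{-n}\|G\|_{1/4}.
\end{equation}
Here $C_0$ is a large absolute constant, and $c$ is chosen small after it. Write $\cD_n=X_{H^{(n)}}$. We have $150\|b\sin\theta\|_{1/4}\leq\frac35e^{1/4}<0.78$. Hence
\[
\|(\cD_n-\cD_*)u\|_{r_n}\leq\tfrac45\|\cD_*u\|_{r_n}\qquad\text{for }u=\bE u .
\]
A Neumann series now gives $u=\bE u$ with $\bE\cD_nu=\bE G^{(n)}$ and
\[
\|\cD_nu\|_{r_n}\leq9e_n,\qquad \|\nabla u\|_{r_n}\leq CLe_n .
\]

For each $t$ let $\Theta_n^\tau$, $\tau\in[0,1]$, be the flow of the Hamiltonian $u(t,\cdot,\cdot)$. Since $CLe_n$ is much smaller than $r_n-r_{n+1}$, we have $\|\Theta_n^\tau-\id\|_{r}\leq CLe_n$ at $r=\frac12(r_n+r_{n+1})$. The change of variables $\Theta_n^1$ pulls $H^{(n)}$ back to
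\begin{equation}\label{eq:Lie}
H^{(n+1)}=H^{(n)}-\int_0^1(\cD_nu)\circ\Theta_n^\tau\,d\tau .
\end{equation}
By Cauchy's estimates $\|G^{(n+1)}-G^{(n)}+\cD_nu\|_r\leq CL2^ne_n^2$. Consequently
\[
e_{n+1}\leq CL2^ne_n^2,\qquad \|G^{(n+1)}-G^{(n)}\|_r\leq Ce_n,
\]
and $\|\nabla(G^{(n+1)}-G^{(n)})\|_{r_{n+1}}\leq C2^ne_n$. Since $\sum2^ne_n\leq2c/L$, the bounds \eqref{eq:ind} propagate.

The same series shows that $G^{(n)}$ and $\Theta_0^1\circ\dots\circ\Theta_n^1-\id$ converge in $\|\cdot\|_{1/8}$. Let $\widetilde G$ be the first limit, and let $\Theta-\id$ be the value of the second at $t=0$. The conjugacy of the period maps passes to the limit. Reality, gradedness, and continuous or holomorphic dependence on the data are preserved at each step, and hence in the limit.
\end{proof}

\section{Normal form: three coefficients}\label{app:frozen}

\begin{proof}[{\bf Proof of Lemma \ref{lem:nf}}]
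Apply Lemma \ref{lem:elim} to \eqref{eq:susp} for $|z|\leq L^{-2}$, and then set $z=\ve$. The modes with $(j,k)=0$ are included in $h$, and the others form $V$. We have $\|\Theta-\id\|_{1/8}=\tO(\ve)$. The coefficient $\widetilde G_{jkl}(z)$ is bounded by $e^{-|l|/8}$ and vanishes to order $|k|$ at $z=0$. So \eqref{eq:coeff} follows from the Schwarz lemma.

{\em Reduction to zero drift.} Consider
\[
H^\circ=\tfrac2{25}\theta+b\cos\theta+zG_1,\qquad G_1=P\chi'(t)\cos(y-t\nu(\theta)).
\]
Its period map is
\begin{equation}\label{eq:frozen}
\theta'=\theta+zP\sin y,\qquad y'=y+2\pi\nu(\theta').
\end{equation}
Let $\widetilde G^\circ$ be the function that Lemma \ref{lem:elim} associates to $H^\circ$. That lemma applies to $H^\circ+w(H-H^\circ)$ for all complex $|w|\leq\ve^{-3}L^{-2}$. By Cauchy's estimates in $w$ and $z$, each Taylor coefficient in $z$ of $\widetilde G-\widetilde G^\circ$ is $\tO(\ve^3)$. Moreover the Taylor remainder of order $m$ of $\widetilde G$ at $z=\ve$ is $\tO(\ve^m)$. So for \eqref{eq:h} we need the mean in $(t,y)$ of $\widetilde G^\circ$ up to order $z^2$. For \eqref{eq:a} we need its coefficient $C_k(\theta)$ of $z^ke^{i(ky-t)}$.

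The modes of $\widetilde G^\circ$ with non resonant $(j,k)$ have $|l|>L$. Their sum is therefore $O(e^{-L/16})$ in $\|\cdot\|_{1/16}$. We call a quantity {\em negligible} if, like this one, it is smaller than any power of $\delta$.

{\em The mean.} Let $\cD=\partial_t+\nu(\theta)\partial_y$. For $H^\circ$, the first generator in the proof of Lemma \ref{lem:elim} is $zu_1+O(z^2)$, where $u_1$ contains only the harmonics $e^{\pm iy}$. The later generators are $O(z^2)$. So the term of order $z$ in $\widetilde G^\circ$ is $G_1-\cD u_1$, which has mean zero and is negligible. By \eqref{eq:Lie}, the term of order $z^2$ is $\frac12\{G_1,u_1\}$, up to negligible terms and terms in the range of $\cD$, which have mean zero.

On the harmonics $e^{\pm iy}$ the operator $\cD$ has a bounded inverse. Hence, up to negligible terms,
\[
u_1=P\,\Re\big[(\chi(t)+\mu(\theta))e^{i(y-t\nu(\theta))}\big],\qquad \mu=\frac1{e^{2\pi i\nu}-1},
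\]
the value of $\mu$ being forced by periodicity in $t$. We compute the bracket in the canonical variables $(y-t\nu(\theta),\theta)$ and use $\Im\mu=-\frac12\cot\pi\nu$. The mean of $\frac12\{G_1,u_1\}$ is
\[
\frac{P^2}{8\pi}\,\Im\mu'=\frac{P^2\nu'}{16\sin^2\pi\nu}.
\]
This proves \eqref{eq:h}.

{\em The resonant coefficients.} To a graded function associate the formal series in $\zeta=ze^{iy}$ obtained by keeping only the terms $z^me^{imy}$. The coefficient of $z^m$ contains no higher harmonic, so this operation respects products and substitutions. It turns \eqref{eq:frozen} into
\begin{equation}\label{eq:semi}
\theta'=\theta+\frac P{2i}\zeta,\qquad \zeta'=\zeta e^{2\pi i\nu(\theta')},
\end{equation}
and it turns $\widetilde G^\circ$ into
\begin{equation}\label{eq:lead}
C_{12}(\theta)\zeta^{12}e^{-it}+C_{13}(\theta)\zeta^{13}e^{-it}+O(\zeta^{14}),
\end{equation}
up to negligible coefficients. In the variables $(\ln\zeta,\theta)$, the two corresponding period maps have the form $T(\ln\zeta,\theta)=(\ln\zeta+2\pi i\nu(\theta),\theta)+O(\zeta)$. They are conjugate by a map $\id+O(\zeta)$.

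Let $\nu(\theta_*)=1/k$ and $\Lambda=e^{2\pi i/k}$. Since $\Lambda^m\neq1$ for $0<m<k$, any such $T$ admits a formal curve
\[
\Gamma(\xi)=\big(\ln\xi+i\eta(\xi),\ \theta_*+\vartheta(\xi)\big),\qquad \eta(0)=\vartheta(0)=0,
\]
unique modulo $\xi^k$, with $T\Gamma(\xi)-\Gamma(\Lambda\xi)=O(\xi^k)$. Let $\mathfrak o(T)$ be the coefficient of $\xi^k$ in the $\theta$-component of this difference. As $\Lambda^k=1$, it does not depend on the terms of order $k$ of $\Gamma$. It is invariant under conjugacies $\id+O(\zeta)$, because their derivative along $\Gamma$ is the identity plus $O(\xi)$. It is also a polynomial in finitely many Taylor coefficients of $T$, so negligible terms change it by a negligible amount.

For \eqref{eq:lead}, the series $\eta,\vartheta$ have no terms of order less than $12$. Integrating the equation for $\theta$ over one period gives $\mathfrak o=-2\pi ikC_k(\theta_*)$, both for $k=12$ and for $k=13$.

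For \eqref{eq:semi}, the curve solves, modulo $\xi^k$,
\[
\begin{split}
\vartheta(\Lambda\xi)-\vartheta(\xi)&=\frac P{2i}\,\xi e^{i\eta(\xi)},\\
\eta(\Lambda\xi)-\eta(\xi)&=2\pi\big[\nu(\theta_*+\vartheta(\Lambda\xi))-\nu(\theta_*)\big].
\end{split}
\]
Write $\eta=\sum\eta_m\xi^m$ and $e^{i\eta}=\sum w_m\xi^m$. Then $\mathfrak o=\frac P{2i}w_{k-1}$. Hence, up to a negligible error,
\[
C_k(\theta_*)=\frac P{4\pi k}\,w_{k-1}.
\]

Give the derivative $\nu^{(n)}(\theta_*)$ the weight $n$. By induction, $\eta_m$ and $w_m$ are $P^m$ times polynomials in these derivatives, homogeneous of weight $m$, with coefficients depending only on $k$. To find the coefficient of $(\nu')^m$ we set the higher derivatives to zero. The recursion then becomes
\[
i\eta_m=\frac{-\pi P\nu'}{4\sin^2(\pi m/k)}\,w_{m-1},\qquad 0<m<k .
\]
In this case $i\eta_m$ and $w_m$ are, by induction, positive multiples of $(-P\nu')^m$. So the monomial $(\nu')^{k-1}$ occurs in $w_{k-1}$ with a non zero coefficient.

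For our function $\nu$, the derivatives of odd order at $\theta_*$ equal $\pm\nu'(\theta_*)$. Those of even order equal $\pm(\frac2{25}-\frac1k)$, independently of $b$. Thus $\frac P{4\pi k}w_{k-1}=P^kQ_k(\nu'(\theta_*))$ for a fixed polynomial $Q_k$. In a monomial of weight $k-1$, the number of factors of odd order has the parity of $k-1$, and it equals $k-1$ only for $(\nu')^{k-1}$. Hence $Q_k$ has degree $k-1$ and the stated parity. This proves \eqref{eq:a}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Avez} A.~Avez, \emph{Anosov diffeomorphisms}, Topological Dynamics (Fort Collins, 1967), Benjamin, New York, 1968, pp.~17--51.

\bibitem{BFL} Y.~Benoist, P.~Foulon and F.~Labourie, \emph{Flots d'Anosov \`a distributions stable et instable diff\'erentiables}, J. Amer. Math. Soc. \textbf{5} (1992), 33--74.

\bibitem{BL} Y.~Benoist and F.~Labourie, \emph{Sur les diff\'eomorphismes d'Anosov affines \`a feuilletages stable et instable diff\'erentiables}, Invent. Math. \textbf{111} (1993), 285--308.

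\bibitem{Fang} Y.~Fang, \emph{Geometric Anosov flows of dimension five with smooth distributions}, J. Inst. Math. Jussieu \textbf{4} (2005), 333--362.

\bibitem{Feres} R.~Feres, \emph{The invariant connection of a $\frac12$-pinched Anosov diffeomorphism and rigidity}, Pacific J. Math. \textbf{171} (1995), 139--155.

\bibitem{FK} L.~Flaminio and A.~Katok, \emph{Rigidity of symplectic Anosov diffeomorphisms on low dimensional tori}, Ergodic Theory Dynam. Systems \textbf{11} (1991), 427--441.

\bibitem{Ghys87} \'E.~Ghys, \emph{Flots d'Anosov dont les feuilletages stables sont diff\'erentiables}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{20} (1987), 251--270.

\bibitem{Ghys93} \'E.~Ghys, \emph{Rigidit\'e diff\'erentiable des groupes fuchsiens}, Publ. Math. IH\'ES \textbf{78} (1993), 163--185.

\bibitem{GP} J.~M. Greene and I.~C. Percival, \emph{Hamiltonian maps in the complex plane}, Phys. D \textbf{3} (1981), 530--548.

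\bibitem{Gu} R.~Gu, \emph{Smooth stable foliations of Anosov diffeomorphisms}, C. R. Math. Acad. Sci. Paris \textbf{362} (2024), 1763--1771.

\bibitem{HS} B.~Helffer and J.~Sj\"ostrand, \emph{Analyse semi-classique pour l'\'equation de Harper}, M\'em. Soc. Math. France (N.S.) \textbf{34} (1988).

\bibitem{HK} S.~Hurder and A.~Katok, \emph{Differentiability, rigidity and Godbillon--Vey classes for Anosov flows}, Publ. Math. IH\'ES \textbf{72} (1990), 5--61.

\bibitem{Koch99} H.~Koch, \emph{A renormalization group for Hamiltonians, with applications to KAM tori}, Ergodic Theory Dynam. Systems \textbf{19} (1999), 475--521.

\bibitem{Koch04} H.~Koch, \emph{A renormalization group fixed point associated with the breakup of golden invariant tori}, Discrete Contin. Dyn. Syst. \textbf{11} (2004), 881--909.

\bibitem{dlL} R.~de~la Llave, \emph{Smooth conjugacy and S-R-B measures for uniformly and non-uniformly hyperbolic systems}, Comm. Math. Phys. \textbf{150} (1992), 289--320.

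\bibitem{MacKay} R.~S. MacKay, \emph{A renormalisation approach to invariant circles in area-preserving maps}, Phys. D \textbf{7} (1983), 283--300.

\bibitem{VNM} D.~L. Vainchtein, A.~I. Neishtadt and I.~Mezi\'c, \emph{On passage through resonances in volume-preserving systems}, Chaos \textbf{16} (2006), 043123.

\end{thebibliography}

\end{document}
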